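\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\tow}{tow}
\DeclareMathOperator{\Circ}{Circ}
\DeclareMathOperator{\Look}{Look}
\DeclareMathOperator{\Zero}{Zero}
\DeclareMathOperator{\Prog}{Prog}
\DeclareMathOperator{\dec}{dec}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}

\title{Fox's removal bound is tight for every graph\\ of large chromatic number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By the graph removal lemma, an $n$-vertex graph that is $\varepsilon$-far from $H$-free has $\delta_H(\varepsilon)n^{|V(H)|}$ copies of $H$. Fox bounded $1/\delta_H(\varepsilon)$ by a tower of height $O(\log(1/\varepsilon))$, whereas the constructions of Ruzsa--Szemer\'edi and Alon give only a quasi-polynomial lower bound. We prove the following.
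\begin{itemize}
\item If the core of $H$ has a $4$-connected subgraph, then $1/\delta_H(\varepsilon)$ is a tower of height $\Theta(\log(1/\varepsilon))$. This covers every graph containing $K_5$, and every graph of chromatic number at least $13$, whatever its girth.
\item The removal lemma for $K_4$ has no quasi-polynomial bound.
\end{itemize}
The proofs combine Behrend's construction with secret sharing and with a coupling of three random variables that have no mean.
\end{abstract}

\section{Introduction}

\subsection{Background and previous results}

An $n$-vertex graph is \emph{$\varepsilon$-far from $H$-free} if destroying all its copies of $H$ takes at least $\varepsilon n^2$ edge deletions. Let $\delta_H(\varepsilon)$ be the supremum of all $\delta$ such that, for large $n$, each such graph has at least $\delta n^{|V(H)|}$ copies of $H$. The graph removal lemma, which originates in the work of Ruzsa and Szemer\'edi \cite{RS}, says that $\delta_H(\varepsilon)>0$; see \cite{CF} for its history and uses.

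Gowers \cite{Gowers} showed that Szemer\'edi's regularity lemma needs tower-type bounds, so no direct application of it can bound $\delta_H$ well. Fox found a different proof. Write $\tow(x)$ for a tower of twos of height $\lfloor x\rfloor$.

\begin{theorem}[Fox \cite{Fox}]\label{thm:fox}
For every graph $H$ we have $1/\delta_H(\varepsilon)\le\tow(O_H(\log(1/\varepsilon)))$.
\end{theorem}

Using Behrend's progression-free sets \cite{Behrend}, Ruzsa and Szemer\'edi proved $1/\delta_H(\varepsilon)\ge 2^{c\log^2(1/\varepsilon)}$ for the triangle, and Alon \cite{Alon} extended this to all non-bipartite $H$. Refinements of Behrend's construction, such as \cite{EHPS,LS}, affect only $c$. The survey \cite{GS} lists as a major open problem whether the tower in Theorem~\ref{thm:fox} can be removed.

There was some reason to hope that it can. Roth's theorem and the corners theorem, two classical consequences of the removal lemma, have quasi-polynomial bounds \cite{KM,JLLOS}. Towers also disappear from several \emph{asymmetric} removal lemmas, in which the graph that is hard to remove differs from the graph being counted. Improving a result of Csaba \cite{Csaba}, Gishboliner, Shapira and Wigderson \cite{GSW} obtained polynomial bounds for pairs of odd cycles, and Gir\~ao, Hurley, Illingworth and Michel \cite{GHIM} found polynomial pairs of every chromatic number.

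\subsection{An optimal result for graphs of large chromatic number}

Our main theorem determines the order of the tower height for a wide class of graphs. The \emph{core} of $H$ is the smallest subgraph $K$ such that $H$ has a homomorphism to $K$. Every endomorphism of a core is an automorphism \cite{HN}.

\begin{theorem}\label{thm:main}
If the core of $H$ has a $4$-connected subgraph, then, as $\varepsilon\to0$,
\[
1/\delta_H(\varepsilon)=\tow\bigl(\Theta_H(\log(1/\varepsilon))\bigr).
\]
\end{theorem}

A graph and its core have the same clique number and chromatic number. A graph of chromatic number at least $13$ has a subgraph of minimum degree at least $12$, and Mader \cite{Mader} proved that average degree at least $4k$ forces a $(k+1)$-connected subgraph. This gives the following.

\begin{corollary}
The conclusion of Theorem~\ref{thm:main} holds whenever $H\supseteq K_5$ or $\chi(H)\ge13$.
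\end{corollary}

In particular, it holds for graphs of arbitrarily large girth.

Let us describe the proof. We regard the vertices of the $4$-connected subgraph as players, who wish to check that their inputs satisfy some relation. They may only impose conditions on adjacent pairs, and the probability that valid inputs meet these conditions will be $\varepsilon$. This point of view comes from communication complexity \cite{CFL,LPS,AS}. The players may also receive witnesses, provided that the witnesses of adjacent players are independent and uniform. There are three ideas.

First, Behrend's argument checks $n$ linear relations modulo $Q$ once $O(n)$ carries are known (see \cite{LS}). The classical construction fixes the carries, at a cost of $2^{-O(n)}$ in probability. We instead supply them as secret-shared witnesses. The validity of the shares is expressed by a Boolean circuit of size roughly $n$, however large $Q$ is. The techniques of Shamir \cite{Shamir} and of Ben-Or, Goldwasser and Wigderson \cite{BGW} turn this circuit into linear relations modulo small primes, and the Chinese remainder theorem packs many of these into a single relation modulo $Q$. We are then back at the original problem with $n$ halved.

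Second, we make each halving almost free. Simons \cite{Simons} observed that the expectation of a sum of three random variables is not determined by their marginals. We share the carries using an explicit example of this phenomenon due to Puccetti, Rigo, Wang and Wang \cite{PRWW}. All pair conditions then hold with high probability, and what is left to check is a short list of coordinates of the inputs.

Third, each list is known to two pairs of players. This lets us check the lists from all the halvings together, losing only a constant factor in probability. The sharing used here is the additive one familiar from private information retrieval \cite{CGKS}. Altogether, a constant factor in $\varepsilon$ replaces $n$ by $\log n$.

One inspiration was a theorem of Gladkov, Kolesnikov and Zimin \cite{GKZ}, that a single cubic statistic forces three pairwise independent uniform numbers to have bitwise sum zero. We do not use it in the proof.

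\subsection{The clique on four vertices}

Four players are too few for the secret sharing above. An algebraic substitute still gives a bound that exceeds $2^{\log^C(1/\varepsilon)}$ for every $C$.

\begin{theorem}\label{thm:K4}
If $H\supseteq K_4$, then $1/\delta_H(\varepsilon)\ge 2^{2^{c\sqrt{\log(1/\varepsilon)}}}$ for some $c>0$ and all small $\varepsilon$.
\end{theorem}

Our methods give nothing new for the triangle.

\subsection{Applications to asymmetric removal and property testing}

Theorem~\ref{thm:main} also determines how many random vertices are needed to detect $H$ in a graph that is $\varepsilon$-far from $H$-free. A sample of $O_H(1/\delta_H(\varepsilon))$ vertices suffices. Conversely, if there are only $\delta n^{|V(H)|}$ copies, then $q$ random vertices span one with probability at most $\delta q^{|V(H)|}$. So for the graphs in Theorem~\ref{thm:main} the answer is $\tow(\Theta_H(\log(1/\varepsilon)))$.

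The asymmetric clique removal lemma studied in \cite{GSW} can be just as inefficient.

\begin{corollary}\label{cor:asym}
For every $s\ge5$ there is $c>0$ such that, for all small $\varepsilon$ and all large $n$, some $n$-vertex graph is $\varepsilon$-far from $K_s$-free and has at most $n^5/\tow(c\log(1/\varepsilon))$ copies of $K_5$.
\end{corollary}

\paragraph{Paper organization:}
Section~\ref{sec:red} defines reductions and turns them into graphs. Section~\ref{sec:main} proves Theorem~\ref{thm:main} and Corollary~\ref{cor:asym}, assuming one proposition, which is proved in Section~\ref{sec:step}. Section~\ref{sec:K4} treats $K_4$, and Section~\ref{sec:end} has open problems. Logarithms are to base $2$, and $\log^*n$ is the least integer $j$ with $\tow(j)\ge n$.

\section{Reductions imply lower bounds}\label{sec:red}

Fix a connected graph $\Gamma$ on $[t]$, where $t\ge3$, and call its vertices \emph{players}. Implied constants may depend on $\Gamma$. A \emph{relation} is a subset $R\subseteq X_1\times\dots\times X_t$ of a product of non-empty finite sets, and player $i$ \emph{holds} the $i$th coordinate. In a product of relations, each player holds one coordinate of each factor. Let $\top$ be the relation that is always true, with every $X_i$ a singleton. For a finite abelian group $A$, let
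\[
\Zero(A)=\{a\in A^t:a_1+\dots+a_t=0\}.
\]
A random $w\in\prod W_i$ is \emph{edge-uniform} if $(w_i,w_j)$ is uniform on $W_i\times W_j$ for every $ij\in E(\Gamma)$.

\begin{definition}[reduction]
Let $R\subseteq\prod X_i$ and $R'\subseteq\prod X_i'$. Consider non-empty finite sets $W_i$, maps $\phi_i:X_i\times W_i\to X_i'$, and a random \emph{test} $G$, consisting of sets $G_{ij}\subseteq(X_i\times W_i)\times(X_j\times W_j)$ for $ij\in E(\Gamma)$. An input $x\in\prod X_i$ and a \emph{witness} $w\in\prod W_i$ \emph{pass} if $((x_i,w_i),(x_j,w_j))\in G_{ij}$ for every edge $ij$, and $(\phi_i(x_i,w_i))_i\in R'$. We write $R\to_\rho R'$ if these data can be chosen so that the following hold.
\begin{itemize}
\item \emph{Soundness.} For every outcome of $G$, if some $(x,w)$ passes then $x\in R$.
\item \emph{Completeness.} For every $x\in R$ there is an edge-uniform random witness $w$, independent of $G$, such that $(x,w)$ passes with probability at least $\rho$. We call it the \emph{honest} witness.
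\end{itemize}
\end{definition}

When we mention no test, each $G_{ij}$ contains all pairs.

\begin{lemma}\label{lem:compose}
If $R\to_\rho R'$ and $R'\to_{\rho'}R''$, then $R\to_{\rho\rho'}R''$. If $R\to_\rho R'$, then $R\times T\to_\rho R'\times T$ for every relation $T$. Finally, $R\to_{1/\max(1,|R|)}\top$.
\end{lemma}
\begin{proof}
For the first claim, use pairs $(w,w')$ as witnesses and apply both tests, chosen independently. Take $w$ honest for $x$. Given $w$, take $w'$ honest for $\phi(x,w)$ if this lies in $R'$, and uniform otherwise. Since $w'$ is edge-uniform conditionally on $w$, the pair is edge-uniform. For the second claim, carry the extra input along. For the third, let the test accept only one uniformly random element of $R$, or nothing if $R$ is empty.
\end{proof}

\begin{lemma}\label{lem:graph}
Let $H$ have $h$ vertices, and let $\Gamma$ be an induced subgraph of its core $K$. If $\Zero(A)\to_\rho\top$, then $\delta_H(\rho/(4h^4))\le1/|A|$.
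\end{lemma}
\begin{proof}
Put $V_i=A\times W_i$. Choose $a\in\Zero(A)$ uniformly, choose an honest witness $w$, and let $v_i=(a_i,w_i)$. Then $v$ is edge-uniform. Fix an outcome of the test that $v$ passes with probability at least $\rho$, and view it as a graph with parts $V_i$. For each vertex $i$ of $K$ outside $\Gamma$, add a part $V_i=\{v_i\}$. Join $V_i$ and $V_j$ completely when $ij\in E(K)\setminus E(\Gamma)$.

Call a tuple in $\prod_{i\in V(K)}V_i$ \emph{canonical} if its $i$th and $j$th entries are adjacent for all $ij\in E(K)$. By soundness, at most a $1/|A|$ fraction of tuples are canonical. On the other hand, $v$ is canonical with probability at least $\rho$, and $(v_i,v_j)$ is uniform for all $ij\in E(K)$.

For large $n$, replace each vertex of $V_i$ by $\lfloor n/(h|V_i|)\rfloor$ clones. The new parts $U_i$ have sizes between $n/(2h)$ and $n/h$. Add isolated vertices to get an $n$-vertex graph $G$.

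A homomorphism $K\to G$, followed by the projection onto $K$, is an automorphism of $K$. So it is a canonical tuple up to an automorphism, and there are at most $h^{|V(K)|}\prod|U_i|/|A|\le n^{|V(K)|}/|A|$ such homomorphisms. As $K\subseteq H$, the graph $G$ has at most $n^h/|A|$ copies of $H$.

Now fix a homomorphism $\psi:H\to K$. Sample $v$, and then a uniform injection sending each $y\in V(H)$ to a clone of $v_{\psi(y)}$. This is a copy of $H$ with probability at least $\rho$. The image of each edge of $H$ is uniform on some $U_i\times U_j$, so a given edge of $G$ is used with probability at most $4h^4/n^2$. Hence any set of edges meeting all copies of $H$ has size at least $\rho n^2/(4h^4)$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

In this section and the next, $\Gamma$ is $4$-connected. In particular $t\ge5$, and we can fix four distinct neighbors $\nu_1(i),\dots,\nu_4(i)$ of each player $i$.

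Our Boolean circuits have one output, and their gates compute arbitrary functions of at most two bits. Their inputs are either \emph{ordinary} or \emph{auxiliary}. A circuit \emph{accepts} an ordinary input if some auxiliary input makes the output $1$. Its \emph{size} is the number of inputs and gates. Let $\Circ(S)$ consist of the relations in which each player holds a bit string, and membership means acceptance by a circuit of size at most $S$. We shall prove the following.

\begin{theorem}\label{thm:circuits}
Every $R\in\Circ(S)$, where $S\ge2$, satisfies $R\to_\rho\top$ with $\rho\ge2^{-O(\log^*S)}$.
\end{theorem}

We need a crude form of the Gilbert--Varshamov bound.

\begin{lemma}\label{lem:code}
For every squarefree $Q\ge2$ and every $n$, there is a homomorphism $E:\Z_Q^n\to\Z_Q^{8n}$ such that $E(a)$ has more than $n$ non-zero coordinates whenever $a\ne0$.
\end{lemma}
\begin{proof}
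By the Chinese remainder theorem we may assume that $Q$ is prime. A random linear map fails with probability at most $Q^n\binom{8n}{n}Q^{-7n}\le(8e/Q^6)^n<1$.
\end{proof}

\subsection{From circuits to arithmetic progressions}

\begin{lemma}\label{lem:circ}
There is a constant $C_0\ge1$ with the following property. Let $Q$ be a product of $k$ distinct primes greater than $t$. If $R\in\Circ(S)$, $S\ge k$ and $n\ge C_0S/k$, then $R\to_1\Zero(\Z_Q^n)$.
\end{lemma}
\begin{proof}
For each input and gate of the circuit, give one witness bit to each of the players $1,\dots,5$, and interpret the sum of these bits modulo $2$ as its value. The honest witness takes an accepting computation and chooses the bits uniformly subject to their sums. This is edge-uniform. So $R$ reduces, with $\rho=1$, to a conjunction of at most $S+1$ constraints: the ordinary inputs are right, each gate is evaluated correctly, and the output is $1$. Each constraint involves at most $15$ bits, each held by some player.

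We claim that such a constraint, on bits $y_1,\dots,y_d$, reduces with $\rho=1$ to $\Zero(\F_p^{O(1)})$ for every prime $p\ge7$. Write the constraint as $\sum_{I\subseteq[d]}a_I\prod_{j\in I}y_j=0$ over $\F_p$. For each $I\subseteq[d]$, give player $i\le5$ a witness $z_I(i)\in\F_p$. Put
\[
\Lambda(f)=5f(1)-10f(2)+10f(3)-5f(4)+f(5),
\]
so that $\Lambda(f)=f(0)$ for polynomials of degree at most $4$. Impose the equations
\begin{gather*}
z_I(i)-3z_I(i+1)+3z_I(i+2)-z_I(i+3)=0\qquad(i=1,2),\\
\Lambda(z_\varnothing)=1,\qquad \Lambda(z_{\{j\}})=y_j,\qquad
\Lambda\bigl(z_I-z_{I\setminus\{j\}}z_{\{j\}}\bigr)=0\quad(j\in I),\qquad
\Lambda\Bigl(\sum_Ia_Iz_I\Bigr)=0.
\end{gather*}
Each has the form $\sum_i\phi_i=0$, with $\phi_i$ depending only on what player $i$ holds. The first line says that each $z_I$ is a polynomial of degree at most $2$. The second then gives $z_I(0)=\prod_{j\in I}y_j$, and hence the constraint. For the honest witness, take the $z_I$ to be independent uniform polynomials of degree at most $2$ with these constant terms. The values of such a polynomial at two distinct non-zero points are independent and uniform. This proves the claim.

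Finally, divide the constraints evenly among the prime factors of $Q$. Each prime $p$ receives $O(S/k)$ equations, which we pad to $n$ with trivial ones, and $\prod_p\F_p^n\cong\Z_Q^n$.
\end{proof}

Let $\mathcal C$ be the set of all sequences $C=(v_1,\dots,v_\ell)$ that form a cycle in $\Gamma$. In the relation $\Prog_C(A)$, player $v_j$ holds $x_j\in A$, the other players hold nothing, and $x_1,\dots,x_\ell$ must be an arithmetic progression.

\begin{lemma}\label{lem:prog}
If $A=\Z_Q^n$ and all prime factors of $Q$ exceed $t$, then $\Zero(A)\to_1\prod_{C\in\mathcal C}\Prog_C(A)$.
\end{lemma}
\begin{proof}
Let $e_{C,v}$ be $1,-2,1$ if $v$ is the first, second or third vertex of $C$, and $0$ otherwise. Player $v$, with input $a_v$, holds a solution $(x_{C,v})_{C\ni v}$ in $A$ of
\begin{equation}\label{eq:local}
\sum_{C\ni v}e_{C,v}x_{C,v}=a_v.
\end{equation}
Formally, $v$ is the first vertex of some cycle, and the witness consists of all the other coordinates. If the values along each cycle form a progression, then summing \eqref{eq:local} over $v$ gives $\sum a_v=0$.

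Now suppose that $\sum a_v=0$. Call a family $(x_{C,v})$ \emph{valid} if it satisfies \eqref{eq:local} for all $v$ and is a progression along every cycle. We claim that, for every edge $uv$, any solutions of \eqref{eq:local} at $u$ and at $v$ extend to a valid family. Given this, the valid families form a coset of a subgroup that projects onto $W_u\times W_v$, so a uniform valid family is an edge-uniform honest witness.

Any two terms of a progression of length at most $t$ in $A$ can be prescribed. So we may choose a progression on every cycle that agrees with the given values. The errors in \eqref{eq:local} then vanish at $u$ and $v$, and they sum to zero. The graph $\Gamma'=\Gamma-\{u,v\}$ is $2$-connected, so each of its edges $yy'$ starts a cycle $(y,y',\dots)$ in $\Gamma'$. Adding $(2d,d,0,-d,\dots)$ along this cycle changes the left side of \eqref{eq:local} by $2d$ at $y$, by $-2d$ at $y'$, and by $0$ elsewhere. Since $\Gamma'$ is connected and $Q$ is odd, such changes can remove all the errors.
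\end{proof}

\subsection{Checking many lookups at once}

\begin{definition}[lookup relation]
A relation belongs to $\Look(m)$ if it has the following form. Player $i$ holds a bit string $x_i$ and a \emph{table} $\Psi_i:P_i\to\{0,1\}^{r_i}$, where $P_i$ is a fixed finite set of any size. There are two \emph{pointers} $\pi_i,\pi_i'\in P_i$, the first a function of $(x_i,x_{\nu_3(i)})$ and the second a function of $(x_i,x_{\nu_4(i)})$. A circuit of size at most $m$ has ordinary inputs $x_i$ and $z_i\in\{0,1\}^{r_i}$ for $i\in[t]$, and never accepts if $\pi_i\ne\pi_i'$ for some $i$. The relation holds if this circuit accepts with $z_i=\Psi_i(\pi_i)$.
\end{definition}

Taking $r_i=0$ shows that $\Circ(m)\subseteq\Look(m)$. A product of $j$ relations from $\Look(m)$ reduces, with $\rho=1$, to a relation in $\Look(j(m+1))$: concatenate the pointers, and let the new table return the concatenated entries.

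\begin{lemma}\label{lem:look}
Every $R\in\Look(m)$ satisfies $R\to_{32^{-t}}R'$ for some $R'\in\Circ(O(m^2))$.
\end{lemma}
\begin{proof}
Pad all table entries to a common length $r$, a power of two with $m\le r<2m$. Let $E:\F_2^r\to\F_2^{8r}$ be as in Lemma~\ref{lem:code}, and put $e(z)=(-1)^{E(z)}\in\{\pm1\}^{8r}$. Then $\langle e(z),e(z')\rangle-8r$ is $0$ if $z=z'$, and lies in $[-16r,-2r]$ otherwise.

For each $i$, give witnesses $g_i,g_i',g_i''\in\Z_{32r}^{8r}$ to the players $i,\nu_3(i),\nu_4(i)$, respectively. The relation $R'$ says that there are $z_1,\dots,z_t$ such that the circuit of $R$ accepts $(x,z)$ and $g_i+g_i'+g_i''=e(z_i)$ for all $i$. It does not involve the tables, and it lies in $\Circ(O(m^2))$.

The edges $i\nu_3(i)$ and $i\nu_4(i)$ determine, respectively, the residues
\[
\alpha_i=\langle e(\Psi_i(\pi_i)),g_i+g_i'\rangle
\quad\text{and}\quad
\alpha_i'=8r-\langle e(\Psi_i(\pi_i')),g_i''\rangle
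\]
in $\Z_{32r}$. The test chooses independent uniform $\theta_i\in\Z_{32r}$, and requires both $\alpha_i$ and $\alpha_i'$ to lie in $\theta_i+\{0,\dots,r-1\}$.

If $R'$ holds, then $\pi_i=\pi_i'$, so $\alpha_i-\alpha_i'\equiv\langle e(\Psi_i(\pi_i)),e(z_i)\rangle-8r$. The test forces this residue to have a representative in $(-r,r)$. Hence $z_i=\Psi_i(\pi_i)$, and $R$ holds.

The honest witness takes independent uniform triples with sums $e(\Psi_i(\pi_i))$. Any two members of a triple are independent and uniform. Moreover $\alpha_i=\alpha_i'$, so the test is passed with probability $32^{-t}$.
\end{proof}

\subsection{The iteration}

The next proposition is the main step. Its two essential features are that the size of $R'$ does not depend on $Q$, and that $\rho$ is close to $1$.

\begin{proposition}\label{prop:step}
Let $C\in\mathcal C$, and let $Q>1$ be squarefree with all prime factors greater than $t$. Let $n$ and $D$ be sufficiently large powers of two with $D\ge\max(Q,\log n)$ and $n\ge D^4$. Then $\Prog_C(\Z_Q^n)\to_\rho R'\times R''$, where
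\[
\rho\ge1-O(Q^4/D),\qquad R'\in\Circ\bigl(O(n(\log\log n)^3)\bigr),\qquad R''\in\Look(D^{O(1)}).
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:circuits}]
Let $S$ be large. Put $L=\log\log S$, $k=\lceil L^4\rceil$ and $D=2^{\lceil L^5\rceil}$, and let $Q$ be the product of the first $k$ primes greater than $t$. Then $\log Q=O(k\log k)=o(L^5)$.

Suppose that $R_0\in\Circ(S')$ with $D^5\le S'\le S$. Let $n$ be the power of two in $[C_0S'/k,2C_0S'/k)$. Then $D^4\le n\le S$ and $\log n\le D$. Apply Lemmas~\ref{lem:circ} and~\ref{lem:prog}, and then apply Proposition~\ref{prop:step} to each of the $O(1)$ cycles. Since $nL^3=O(S'/L)$, we get
\[
R_0\to_{1-D^{-1/2}}R'\times R'',\qquad R'\in\Circ(S'/2),\quad R''\in\Look(D^{O(1)}).
\]

Start from $R$ and repeat this on the circuit factor until its size is below $D^5$. There are at most $\log S=2^L$ steps, so the product of their success probabilities is at least $1/2$. The final circuit factor and all the lookup factors merge into one relation in $\Look(D^{O(1)})$, to which we apply Lemma~\ref{lem:look}. Thus $R$ reduces, with $\rho=32^{-t}/2$, to a relation in $\Circ(g(S))$, where $g(S)=2^{(\log\log S)^6}$.

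For large $S$ we have $g(g(S))=2^{(6\log L)^6}\le\log S$. So a constant loss in $\rho$ takes us from $\Circ(S)$ to $\Circ(\log S)$. After at most $\log^*S$ such rounds the circuit has bounded size, and the last part of Lemma~\ref{lem:compose} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The upper bound is Theorem~\ref{thm:fox}. Adding edges preserves $4$-connectivity, so the core of $H$ has a $4$-connected induced subgraph $\Gamma$. We have $\Zero(\F_2^n)\in\Circ(O(n))$. By Theorem~\ref{thm:circuits} and Lemma~\ref{lem:graph}, there is a constant $C_H$ such that $\delta_H(\varepsilon)\le2^{-n}$ whenever $n\ge 2$ and $\varepsilon\le2^{-C_H\log^*n}$. Take $n=\tow(\log(1/\varepsilon)/C_H)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:asym}]
Take $\Gamma=K_5$ and $A=\F_2^m$. Consider the $5$-partite graph and the random tuple $v$ from the proof of Lemma~\ref{lem:graph}, with $\rho=2^{-O(\log^*m)}$. For each $5$-set $J\subseteq[s]$, take a copy of this graph with parts $(V_i^J)_{i\in J}$. Let $V_i=\prod_{J\ni i}V_i^J$, and join vertices of $V_i$ and $V_j$, for $i\ne j$, if they are adjacent in every coordinate $J\supseteq\{i,j\}$.

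In any five parts, at most a $2^{-m}$ fraction of the tuples are cliques. Independent copies of $v$ give a pairwise uniform $s$-tuple that is a clique with probability at least $\rho^{\binom s5}$. Blow up as in Lemma~\ref{lem:graph}, and take $m=\tow(c\log(1/\varepsilon))$ for small $c=c(s)$.
\end{proof}

\section{Proof of Proposition \ref{prop:step}}\label{sec:step}

Call a random variable $z$ \emph{geometric} if $\Pr(z=j)=2^{-j-1}$ for $j\ge0$. The following lemma is a truncated form of the coupling in \cite{PRWW}. It splits a bit into three shares and a rare correction, in such a way that the law of each share does not depend on the bit.

\begin{lemma}\label{lem:share}
Let $\kappa\ge1$ be an integer, and put $\gamma(u)=2^u$ for $u\le\kappa$ and $\gamma(u)=0$ for $u>\kappa$. For each $c\in\{0,1\}$ there is a random quadruple $(u,v,w,\omega)$ such that
\begin{equation}\label{eq:share}
c=\gamma(u)+\gamma(v)-\gamma(w+1)-2^{\kappa+1}\omega.
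\end{equation}
Here $u$ and $v$ are geometric, $w$ has the law of $\min(z,\kappa)$ for geometric $z$, and $\omega\in\{0,1\}$ vanishes unless $w=\kappa$. Each term on the right has second moment at most $2^{\kappa+1}$.
\end{lemma}
\begin{proof}
Let $z$ be geometric and $w=\min(z,\kappa)$. If $c=0$, take $u=v=z$, and let $\omega=1$ exactly when $z=\kappa$. If $c=1$, take $\omega=0$, and let $(u,v)$ be $(z+1,0)$ or $(0,z+1)$ with equal probability. Identity \eqref{eq:share} is immediate in each of the cases $z<\kappa$, $z=\kappa$ and $z>\kappa$. The first two terms have second moment $\sum_{j\le\kappa}2^{j-1}$, the third has $\sum_{j<\kappa}2^{j+1}$, and the last has at most $4^{\kappa+1}2^{-\kappa-1}$.
\end{proof}

Witnesses have to be uniform, so we need to generate these shares cheaply from uniform strings.

\begin{lemma}\label{lem:decode}
Let $M$ and $D$ be sufficiently large powers of two with $M\ge D^4$ and $\log M=O(D)$, and let $2^\kappa=M/D$. Split $[M]$ into $D^3$ equal intervals. There are maps $\dec$, from strings $\sigma\in\{0,1\}^{3M}$ to $\Z_{\ge0}^M$, and $\mathcal L$, from strings $\pi\in\{0,1\}^{\kappa D^3}$ to subsets of $[M]$, with the following properties.
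\begin{enumerate}
\item[(a)] For uniform $\sigma$, the vector $\dec(\sigma)$ is within total variation distance $1/D$ of a vector of independent geometric variables.
\item[(b)] The set $\mathcal L(\pi)$ has at most one element in each interval. For uniform $\pi$, it is within total variation distance $1/D$ of a set containing each element independently with probability $2^{-\kappa}$.
\item[(c)] The entries of $\dec(\sigma)$ are $O(\log M)$. Both $\dec(\sigma)$ and the indicator vector of $\mathcal L(\pi)$ can be computed with $O(M(\log\log M)^3)$ gates.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $B$ be a power of two in $[12\log M,24\log M)$. Cut $\sigma$ into $M/B$ blocks of length $3B$. From each block, output the lengths of the runs of zeros that precede its first $B$ ones. If it has fewer than $B$ ones, output $B$ zeros. In an infinite uniform string these run lengths are independent and geometric, and by Hoeffding's inequality a block has too few ones with probability at most $e^{-B/6}$. As $Me^{-B/6}\le1/D$, this gives (a).

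The intervals have length $T=M/D^3=2^\kappa/D^2$. Read $\pi$ as $D^3$ numbers in $[2^\kappa]$, one for each interval. If the number is at most $T$, put the corresponding element of the interval in $\mathcal L(\pi)$. Within one interval, only the singletons are more likely here than in the independent model. So the distance for that interval is
\[
T2^{-\kappa}\bigl(1-(1-2^{-\kappa})^{T-1}\bigr)\le D^{-4}.
\]
Summing over the intervals gives (b).

To locate the ones in a block, sort the pairs $(1-\text{bit},\text{position})$. Batcher's network \cite{Batcher} sorts $3B$ items with $O(B\log^2B)$ comparisons, and each comparison takes $O(\log B)$ gates. The run lengths are then found by subtraction. The indicator vector of $\mathcal L(\pi)$ takes $O(T+\kappa)=O(T)$ gates per interval. This gives (c).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Relabel the players so that $C=(1,\dots,\ell)$. Below, $i$ ranges over $[\ell]$, and $x_i\in\Z_Q^n$ is the input of player $i$.

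\medskip\noindent\emph{Step 1: randomizing the input.}
Give player $i$ a witness $r_i\in\Z_Q^{8n}$. With $E$ as in Lemma~\ref{lem:code} and $N=16n$, put
\[
b_i=(r_i,\ r_i+E(x_i))\in\Z_Q^N.
\]
We identify $\Z_Q$ with $\{0,\dots,Q-1\}$. Call the column $b^j=(b_{1,j},\dots,b_{\ell,j})$ \emph{bad} if it is not a progression modulo $Q$.

If $x_1,\dots,x_\ell$ is not a progression, then one of its second differences $y$ is non-zero. Whenever $E(y)_j\ne0$, one of the columns $j$ and $j+8n$ is bad. So in this case more than $n$ columns are bad.

\medskip\noindent\emph{Step 2: Behrend's quadratic form.}
As in \cite{Behrend,Alon}, we use convexity along the cycle. Let
\[
q(y)=(\ell-1)\sum_{i<\ell}(y_{i+1}-y_i)^2-(y_\ell-y_1)^2.
\]
By Cauchy--Schwarz, $q\ge0$, with equality exactly on progressions. Each monomial of $q$ involves one player or two adjacent players. For any $k^1,\dots,k^N\in\Z^\ell$, the number of bad columns is at most
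\[
F=\sum_{j=1}^Nq(b^j+Qk^j).
\]
If a column $b$ is not bad, define its carry $k(b)\in\Z^\ell$ by $b_i+Qk(b)_i=b_1+(i-1)(b_2-b_1)$. Then $|k(b)_i|\le\ell$ and $q(b+Qk(b))=0$.

Fix a power of two $\beta=O(1)$ such that the partial derivatives of $q$ satisfy $|\partial_iq|\le\beta$ on $[-\ell,\ell]^\ell$. Put $M=2\beta N$, and identify $[M]$ with $[N]\times[2\beta]$. Define $\Phi_i\in\Z^M$ by $\Phi_i(j,h)=Qb_{i,j}$. If vectors $c_i\in\{0,1\}^M$ satisfy
\begin{equation}\label{eq:carry}
\partial_iq(k^j)=-\beta+\sum_{h=1}^{2\beta}c_i(j,h)\qquad\text{for all }i,j,
\end{equation}
then expanding $q$ gives
\begin{equation}\label{eq:expand}
F=\sum_j\Bigl(q(b^j)-\beta Q\sum_ib_{i,j}\Bigr)+Q^2\sum_jq(k^j)+\sum_i\langle c_i,\Phi_i\rangle.
\end{equation}

\medskip\noindent\emph{Step 3: the remaining witnesses.}
Apply Lemma~\ref{lem:decode} with $M$ and $D$. A \emph{message} from one player to another is a bit string represented as the sum modulo $2$ of two witness strings, one held by each of them. Player $i$ has the following messages:
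\[
\sigma_{i,1}\text{ to }\nu_1(i),\qquad \sigma_{i,2}\text{ to }\nu_2(i),\qquad
(\sigma_{i,3},\pi_i)\text{ to }\nu_3(i),\qquad \pi_i'\text{ to }\nu_4(i).
\]
The strings $\sigma$ have length $3M$, and $\pi_i,\pi_i'$ have length $\kappa D^3$. There is also a \emph{flag} $f_i\in\{0,1\}^{D^3}$, represented as the sum modulo $2$ of three witness strings held by players $1,2,3$.

These data determine four vectors indexed by $[M]$. Put $u_i=\dec(\sigma_{i,1})$ and $v_i=\dec(\sigma_{i,2})$. If $\alpha\in\mathcal L(\pi_i)$, let $w_i(\alpha)=\kappa$, and let $\omega_i(\alpha)$ be the bit of $f_i$ belonging to the interval of $\alpha$. Otherwise, let $w_i(\alpha)\in\{0,\dots,\kappa-1\}$ be the residue of $\dec(\sigma_{i,3})_\alpha$ modulo $\kappa$, and let $\omega_i(\alpha)=0$. We shall require that, coordinatewise,
\begin{equation}\label{eq:shares}
c_i=\gamma(u_i)+\gamma(v_i)-\gamma(w_i+1)-2^{\kappa+1}\omega_i.
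\end{equation}
Substituting this in \eqref{eq:expand} expresses $F$ as a sum of $s=O(1)$ \emph{statistics}, of three kinds.
\begin{itemize}
\item The \emph{edge statistics} are $\langle\gamma(u_i),\Phi_i\rangle$, $\langle\gamma(v_i),\Phi_i\rangle$ and $-\langle\gamma(w_i+1),\Phi_i\rangle$, together with the sum over $j$ of each monomial of $q(b^j)-\beta Q\sum_ib_{i,j}$. Each is determined by what two adjacent players hold.
\item The \emph{carry statistic} is $Q^2\sum_jq(k^j)$.
\item The \emph{lookup statistics} are $-2^{\kappa+1}\langle\omega_i,\Phi_i\rangle$.
\end{itemize}

\medskip\noindent\emph{Step 4: an ideal experiment.}
Suppose that $x$ is a progression. Choose $r_1,\dots,r_\ell$ to be a uniform progression in $\Z_Q^{8n}$. Put $k^j=k(b^j)$, and choose $c_i$ to satisfy \eqref{eq:carry}, with each $c_i(j,\cdot)$ non-increasing. Given these, draw the quadruples $(u_i(\alpha),v_i(\alpha),w_i(\alpha),\omega_i(\alpha))$ independently from Lemma~\ref{lem:share} with $c=c_i(\alpha)$. No messages are involved yet.

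Each column is now a uniform progression in $\Z_Q$. So the expectation $\mu_Y$ of each statistic $Y$ does not depend on $x$. Since $F=0$ in this experiment,
\begin{equation}\label{eq:means}
\sum_Y\mu_Y=0.
\end{equation}
Each $Y$ is a sum $\sum_{j\le N}Y_j$, in which $Y_j$ and $Y_{j'}$ are independent unless $j\equiv j'\pmod{8n}$. The entries of $\Phi_i$ are at most $Q^2$, so Lemma~\ref{lem:share} gives $\mathbb E\,Y_j^2=O(Q^42^\kappa)$. Hence $\operatorname{Var}Y=O(Q^4n^2/D)$, and Chebyshev's inequality gives
\begin{equation}\label{eq:cheb}
\Pr(Y>\mu_Y+n/s)=O(Q^4/D).
\end{equation}
Call a statistic $Y$ \emph{low} if $Y\le\mu_Y+n/s$.

\medskip\noindent\emph{Step 5: the reduction and its soundness.}
The test requires every edge statistic to be low.

The relation $R'$ reads the witness strings of Step 3. It says that there are integer vectors $k^j\in[-\ell,\ell]^\ell$ and $c_i\in\{0,1\}^M$ satisfying \eqref{eq:carry} and \eqref{eq:shares}, for which the carry statistic is low. It does not read $x$ or $r$, and it has $O(n)$ input bits. By Lemma~\ref{lem:decode}(c), the vectors $u_i,v_i,w_i,\omega_i$ can be computed with $O(n(\log\log n)^3)$ gates. One coordinate of \eqref{eq:shares} compares two sums of $O(1)$ powers of two. This can be decided by repeatedly merging equal exponents, using $O(\log\log n)$ gates. Checking \eqref{eq:carry} takes $O(n)$ gates, as does adding the bounded integers $q(k^j)$ along a binary tree. Thus $R'\in\Circ(O(n(\log\log n)^3))$.

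The relation $R''$ says that $\pi_i=\pi_i'$ for all $i$ and that the lookup statistics are low. Its bit strings are those representing $\pi_i,\pi_i',f_i$. The table of player $i$ sends $\pi$ to the list of values of $\Phi_i$ on $\mathcal L(\pi)$, with a zero for each interval that misses $\mathcal L(\pi)$. Players outside $C$ have trivial tables. Since $\langle\omega_i,\Phi_i\rangle$ is the inner product of $f_i$ with the table entry at $\pi_i$, we have $R''\in\Look(D^{O(1)})$.

If the test, $R'$ and $R''$ all hold, then every statistic is low. By \eqref{eq:means}, $F\le n$. So at most $n$ columns are bad, and by Step 1 the input is a progression.

\medskip\noindent\emph{Step 6: the honest witness.}
Run the ideal experiment, and condition on $r$. Whatever $r$ is, each of $u_i$ and $v_i$ has independent geometric coordinates, and $w_i$ has independent coordinates distributed as $\min(z,\kappa)$.

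Consider also the vectors that Step 3 produces from uniform messages. A geometric variable modulo $\kappa$ has the law of a geometric variable conditioned to be below $\kappa$. So, by Lemma~\ref{lem:decode}, each of the first three vectors is within total variation distance $2/D$ of its ideal counterpart. Using optimal couplings, we can therefore draw $\sigma_{i,1}$ given $u_i$, $\sigma_{i,2}$ given $v_i$, and $(\sigma_{i,3},\pi_i)$ given $w_i$, so that each of these three messages is exactly uniform and decodes to the ideal vector with probability at least $1-2/D$. Do this independently for different $i$.

Put $\pi_i'=\pi_i$, and let $f_i$ record the ideal values of $\omega_i$ on $\mathcal L(\pi_i)$, with zeros for the other intervals. Split all messages and flags into witness strings uniformly and independently. The ideal $\omega_i$ vanishes where $w_i\ne\kappa$, so it is decoded correctly whenever $w_i$ is. If all vectors are decoded correctly and all ideal statistics are low, then the witness passes. By \eqref{eq:cheb}, this has probability $1-O(Q^4/D)$.

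It remains to check edge-uniformity. Fix two players, and again condition on $r$. There is at most one message from each of them to the other. These messages are uniform, and they are independent because they have different senders. So the strings representing them are jointly uniform. Of every other message the two players hold at most one string, and of every flag at most two. These strings are uniform and independent of each other and of all the messages. Finally, the one or two terms of $r$ held by the two players, if any, are independent and uniform, because the prime factors of $Q$ exceed $\ell$.
\end{proof}

\section{Proof of Theorem \ref{thm:K4}}\label{sec:K4}

Let $\Gamma=K_4$, and let $N$ be a large power of two. The number $\prod_{m\le N^3}(9^m-1)$ has at most $4N^6$ prime factors. So there are twelve primes in $(5,N^{10}]$ modulo which $9$ has order greater than $N^3$. Let $Q$ be their product. We show that
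\begin{equation}\label{eq:K4}
\Zero(\Z_Q^{2n})\to_{N^{-O(1)}}\Zero(\Z_Q^n)\qquad\text{for every even }n\le N.
\end{equation}
Iterating \eqref{eq:K4} and using Lemma~\ref{lem:compose} gives $\Zero(\Z_Q^N)\to_\rho\top$ with $\rho=2^{-O(\log^2N)}$. The theorem then follows from Lemma~\ref{lem:graph}.

\paragraph{Carries.}
Let $a_i\in\{0,\dots,Q-1\}^{2n}$ be the inputs, and put $s_j=\sum_ia_{i,j}$. For $c\in\{0,1\}^{[2n]\times[3]}$, let
\[
F=\sum_j\Bigl(s_j^2+\sum_{h=1}^3c_{j,h}\bigl((2h-1)Q^2-2Qs_j\bigr)\Bigr).
\]
If $k_j=\sum_hc_{j,h}$, then the $j$th summand is at least $(s_j-k_jQ)^2$, with equality when $c_{j,1}\ge c_{j,2}\ge c_{j,3}$. So the inputs sum to zero modulo $Q$ if and only if $F=0$ for some $c$. We can write $F=\sum_js_j^2+\sum_i\langle c,\Phi_i\rangle$, where $\Phi_i$ depends only on $a_i$ and has integer entries of size $N^{O(1)}$.

\paragraph{Hiding a bit.}
Let $p>5$ be prime and $\beta=(-3,8,-6,1)$. Consider the equations
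\begin{equation}\label{eq:planes}
\sum_i\beta_iy_i=0,\qquad\sum_i\beta_iy_i^2=0
\end{equation}
over $\F_p$. Their solution set is invariant under translation. Setting $y_1=0$ and eliminating $y_4$ leaves $6(2y_2-y_3)(6y_2-5y_3)=0$. So the solutions with distinct coordinates are exactly $y_i=x+d\lambda_i^c$, where $d\ne0$, $c\in\{0,1\}$ is unique, and
\[
\lambda^0=(0,1,2,4),\qquad\lambda^1=(0,5,6,-4).
\]
Put $\eta_{ij}=(y_i-y_j)^2/(\lambda_i^0-\lambda_j^0)^2$. Then $\eta_{13}=\eta_{24}=9^cd^2$ and $\eta_{14}=\eta_{23}=d^2$. Thus each player $i$ has two neighbors $i',i''$ with $\eta_{ii'}/\eta_{ii''}=9^c$.

\paragraph{The reduction.}
Assign $n/2$ of the $6n$ coordinates of $c$ to each of the twelve primes. For a coordinate $\alpha$ assigned to $p$, give player $i$ a witness $y_{\alpha,i}\in\F_p$. The equations \eqref{eq:planes}, over all $\alpha$, form an instance of $\Zero(\Z_Q^n)$. The test requires $y_{\alpha,i}\ne y_{\alpha,j}$ for $i\ne j$. When these conditions hold, the witness defines a vector $c$.

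Suppose that $\varphi$ is an integer vector known to player $i$, supported on the coordinates assigned to $p$, with entries in $[-N,N]$. Then
\[
\prod_\alpha\eta_{\alpha,ii'}^{\varphi_\alpha}\Big/\prod_\alpha\eta_{\alpha,ii''}^{\varphi_\alpha}=9^{\langle c,\varphi\rangle}\quad\text{in }\F_p.
\]
This determines $\langle c,\varphi\rangle$, as $|\langle c,\varphi\rangle|\le N^2$. Split each $\Phi_i$ according to primes and base-$N$ digits, and expand $\sum_js_j^2$ into the terms $\langle a_i,a_{j}\rangle$. We see that $F$ is a fixed function of $O(1)$ quantities, each known to two players and each having $N^{O(1)}$ possible values.

The test guesses these values uniformly at random. If the guesses give $F=0$, it requires them to be correct, and otherwise it rejects everything. This is sound. For the honest witness, fix $c$ with $F=0$, and put $y_{\alpha,i}=x_\alpha+d_\alpha\lambda_i^{c_\alpha}$ with all $x_\alpha,d_\alpha$ independent and uniform. This is edge-uniform. All $d_\alpha$ are non-zero with probability at least $1-6/N^2$, and the guesses are then right with probability $N^{-O(1)}$. This proves \eqref{eq:K4}.\qed

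\section{Concluding remarks}\label{sec:end}

The triangle removal lemma remains open: $1/\delta_{K_3}$ could still be anywhere between quasi-polynomial and a tower of logarithmic height. Both of our proofs encode a non-linear condition by zero-sum relations while hiding it from every adjacent pair. We do this with five players in Lemma~\ref{lem:circ} and with four in \eqref{eq:planes}, and we know no way to do it with three.

To reach a tower, we used four neighbors of each player. Three of them hold the shares of Lemma~\ref{lem:share}, and the fourth holds a second copy of the pointer. We do not know whether the fourth is necessary.

\begin{problem}
Is $1/\delta_{K_4}(\varepsilon)$ bounded by a tower of constant height in $1/\varepsilon$? What is the least $r$ such that Theorem~\ref{thm:fox} is tight for every graph of chromatic number at least $r$?
\end{problem}

We have shown that $r\le13$, and $r\ge3$ because bipartite graphs have polynomial bounds \cite{Alon}.

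\end{document}
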